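# Hopf differentials and the surjectivity of harmonic maps

Claude

*Autonomous unpublished manuscript*

Heinz [Hz] showed that the unit disk $\mathbb D$ admits no harmonic diffeomorphism onto $\mathbb C$. Schoen [S] asked whether there is one from $\mathbb C$ onto the hyperbolic plane $\mathbb H^2$, and Collin and Rosenberg [C-R] showed that there is. Such a map is determined up to isometry by its Hopf differential, so one would like to know which differentials occur. In this paper we give a necessary and sufficient condition.

We begin with notation. Let $X$ be $\mathbb C$ or $\mathbb D$, and let $ds^2=\sigma^2|dh|^2$ be the metric of curvature $-1$ on $\mathbb H^2$. A *harmonic embedding* is an orientation preserving harmonic diffeomorphism $h$ from $X$ onto an open subset of $\mathbb H^2$. Its Hopf differential $\Phi=\phi\,dz^2=\sigma^2(h)h_z\bar h_z\,dz^2$ is holomorphic. Put
$$e^u=\sigma(h)|h_z|,\qquad g=e^{2u}|dz|^2,\qquad \tau=1-|\phi|e^{-2u}.$$
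Then $0<\tau\le1$ and
$$\tau^2g\le h^*ds^2\le 4g.\tag{0.1}$$
We call $h$ *complete* if $g$ is complete. By (0.1), this holds whenever $h$ is onto.

If $\phi$ is holomorphic on $\mathbb D$, or entire and nonconstant, then $\Phi$ is the Hopf differential of a complete harmonic embedding, unique up to isometry [Wn, W-A, T-W]. Its image is the interior of the convex hull of a closed subset of $\partial\mathbb H^2$ [C-T, Wn]. We call $\Phi$ *surjective* if it is the Hopf differential of a harmonic embedding onto $\mathbb H^2$.

For a polynomial $\phi$ of degree $m\ge1$, the image is an ideal polygon with $m+2$ vertices, and every ideal polygon arises in this way [Hn, HTTW]. For later work on this case and on punctured surfaces, see [A-W, G, L-L-X].

For transcendental $\phi$, the closest work is that of Au, Tam and Wan [A-T-W]. Their Theorem 1.1 says that $Pe^Qdz^2$ is not surjective if $Q=z^n+\cdots$ is a polynomial, $P$ has order less than $n$, and $P$ has only finitely many zeros in a sector around the positive real axis. They also treat iterated exponentials, and in several cases they show that the image has a countable limit set. Their non-surjectivity theorems rest on one sufficient condition: there is a vertical ray whose point at distance $y$ is the center of a flat disk of radius $2\sqrt2(1+\epsilon)\log y$. The surjective maps of [C-R, G-R] come from limits of minimal graphs. We know of no earlier criterion for surjectivity, nor of a growth estimate for a surjective differential on $\mathbb C$.

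A *vertical ray* is a curve $\gamma:[0,\infty)\to X$ with $\phi(\gamma)\gamma'^2=-1$. Let $\rho(y)\in(0,\infty]$ be the supremum of the $\Phi$-lengths for which the horizontal trajectory through $\gamma(y)$ can be followed in both directions without reaching a zero of $\Phi$ or leaving $X$. We call $\gamma$ *wide* if
$$\sum_{k=0}^\infty e^{-2\rho_k}<\infty,\qquad\text{where }\rho_k=\min_{k\le y\le k+1}\rho(y).$$
Our main result (Theorem 1.1) is the following.

> *A holomorphic quadratic differential $\Phi\not\equiv0$ on $\mathbb C$ or $\mathbb D$ is surjective if and only if it has no wide ray.*

In fact the wide rays parametrize the boundary of the image in $\mathbb H^2$. We also prove the following results on $\mathbb C$.

1. Every entire $\phi_0\not\equiv0$ has a multiplier $P$ of arbitrarily slow transcendental growth such that $P\phi_0\,dz^2$ is surjective (Theorem 2.1). So the hypothesis on zeros in [A-T-W, Theorem 1.1] cannot simply be omitted.
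2. It can be omitted for almost every rotation. If $P$ has order less than $\deg Q$, then $e^{i\theta}Pe^Qdz^2$ is surjective only for a set of $\theta$ of Hausdorff dimension zero. The same holds for $e^{i\theta}\phi\,dz^2$ whenever $\phi$ has order less than $1/2$ (Theorem 3.1).
3. The number $1/2$ is sharp. There is a $\phi$ of order $1/2$ such that $c\phi\,dz^2$ is surjective for every $c\ne0$ (Theorem 4.1).
4. Every infinite closed subset of $\partial\mathbb H^2$ is the limit set of a complete harmonic embedding of $\mathbb C$ whose Hopf differential has arbitrarily slow transcendental growth (Theorem 5.1).

The idea that vertical trajectories far from the zeros have exponentially short images is due to Wolf, Minsky and Han [Wf, M, Hn]. We need this estimate with its exact rate, together with a matching lower bound. Both come from pairing the Bochner equation with modifications of $e^{-2|x|}$. The idea of enlarging ideal polygons by small perturbations, used for (4), comes from [C-R].

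The paper is arranged as follows. In §1 we prove the criterion. In §2 we construct surjective differentials. In §3 we prove non-surjectivity for almost all rotations, and in §4 we show that this result is sharp. In §5 we prescribe the image.

## §1 A criterion for surjectivity

In this section $h$ is a complete harmonic embedding, and $c,C,C_j$ denote positive absolute constants. The Bochner equation is
$$\Delta u=e^{2u}-|\phi|^2e^{-2u},$$
so the curvature of $g$ lies in $[-1,0]$.

A *flat chart* is a holomorphic map $F$ from a plane domain into $X$ with $F^*\Phi=d\zeta^2$, where $\zeta=x+iy$. We write $d_\Phi$ for the distance of the metric $|\Phi|=|\phi||dz|^2$. Away from the zeros put $w=u-\frac12\log|\phi|>0$, so that $\tau=1-e^{-2w}$ and $g=e^{2w}|\Phi|$. In a flat chart,
$$\Delta w=2\sinh 2w,\qquad h^*ds^2=4\cosh^2w\,dx^2+4\sinh^2w\,dy^2.\tag{1.1}$$
Since $\Delta\tau=2e^{-2w}\Delta w-4e^{-2w}|\nabla w|^2$, we obtain
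$$\Delta w\ge4w,\qquad \Delta\tau\le4\tau-2\tau^2.\tag{1.2}$$
Comparison with the supersolution $\log\big(2\sqrt2/(1-|\zeta|^2)\big)$ shows that $w\le2$ at the center of any flat disk of radius $1$.

**Lemma 1.1.** *The function $\log\tau$ is $C_0$-Lipschitz with respect to $g$. Hence $\tau$ is $C_0$-Lipschitz with respect to $h^*ds^2$.*

*Proof.* Fix $p\in X$ and let $r$ be the $g$-distance from $p$. The ball $\{r<1\}$ is a smooth disk. Map it conformally onto $\mathbb D$ with $p\mapsto0$, and use this coordinate as $z$.

By Laplacian comparison, $\log\tanh(r/2)$ is superharmonic away from $p$. The maximum principle gives $|z|\le\tanh(r/2)/\tanh(1/2)$, so $u(0)\ge-C$. The function $e^{2u}$ is subharmonic, and its integral is at most $2\pi(\cosh1-1)$. Thus on $|z|\le3/4$ we have $u\le C$, $0\le\Delta u\le C$ and $|\phi|\le C$. Harnack's inequality and interior estimates give
$$|u|+|\nabla u|+|\phi'|\le C\quad\text{on }|z|\le1/2.$$
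So $\tau$ is $C$-Lipschitz there. This gives the required bound at $p$ if $\tau(p)\ge1/4$.

If $\tau(p)<1/4$, then $\tau\le1/2$ on a disk $|z|\le c$. On this disk $w$ is a positive solution of $\Delta w=qw$, where $q=e^{2u}(1-e^{-4w})/w\in[0,C]$. Hence $|\nabla w(0)|\le Cw(0)$, and so $|\nabla\tau(0)|\le C\tau(0)$. The last assertion follows from (0.1). ∎

**Lemma 1.2.** *The function $\log\min(\tau,\frac12)$ is $C_1$-Lipschitz with respect to $d_\Phi$. If some straight segment from $p$ cannot be continued beyond length $\ell$, then $\tau(p)\ge\frac12e^{-C_1\ell}$.*

*Proof.* Where $\tau\le1/2$ we have $g\le2|\Phi|$, so the first assertion follows from Lemma 1.1. A segment that cannot be continued either tends to a zero, where $\tau=1$, or leaves every compact set and so has infinite $g$-length. In both cases $\tau>1/2$ somewhere on it. ∎

**Proposition 1.1.** *For a vertical ray $\gamma$ and an integer $N\ge1$, put*
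$$S_N=\sum_{k<N}e^{-2\rho_k},\qquad I_N=\int_0^N\tau(\gamma(y))\,dy.$$
*Then $I_N\le C(1+S_N)$ and $S_N\le C(1+I_N)$.*

*Proof.* The function $\rho$ is lower semicontinuous. Following horizontal trajectories from $\gamma$ gives a flat chart on $\Omega=\{y>0,\ |x|<\rho(y)\}$ with $F(iy)=\gamma(y)$. We regard $w$ and $\tau$ as functions on $\Omega$. If $\delta_0$ denotes length measure on the line $x=0$, then
$$(\Delta-4)e^{-2|x|}=-4\delta_0.$$

*The first inequality.* Define the 1-Lipschitz function
$$r(y)=\min\Big\{y,\ N-y,\ \inf_{0\le s\le N}\big(\rho(s)+|y-s|\big)\Big\}.$$
Then $\int_0^Ne^{-2r}dy\le1+2S_N$. Put $d=r(y)-|x|$. The set $\{d>0\}$ is bounded and lies in $\Omega$. It contains the unit disk about each point of $\{d\ge2\}$, so $w\le2$ at those points.

Let $\eta$ be the convolution of the indicator function of $\{d>4\}$ with a fixed mollifier supported in the unit disk. Then $\eta=1$ where $d\ge6$ and $\eta=0$ where $d\le2$. Moreover
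$$(\Delta-4)\big(\eta e^{-2|x|}\big)=-4\eta\,\delta_0+E,$$
where $E$ is supported in $\{2\le d\le6\}$ and $|E|\le Ce^{-2r(y)}$. Pairing with $w$ and using (1.2) gives
$$4\int\eta w(iy)\,dy\le\iint wE\le C\int_0^Ne^{-2r}dy.$$
Where $r\ge6$ we use $\tau\le2w$, and elsewhere we use $\tau\le1\le e^{12}e^{-2r}$. This proves the first inequality.

*The second inequality.* Put
$$m(y)=e^{-2y}+e^{-2(N-y)}+\sum_{k<N}e^{-2\rho_k}e^{2-2|y-k|},\qquad \psi=\big(e^{-2|x|}-m(y)\big)_+ .$$
We have $m>e^{-2\rho}$ on $[0,N]$ and $m>1$ off $(0,N)$. So $\psi$ is a Lipschitz function with compact support in $\Omega\cap\{y<N\}$. Since $m''\le4m$ as distributions, Kato's inequality gives
$$(\Delta-4)\psi\ge-4\delta_0|_{[0,N]}.$$
By (1.2),
$$2\iint\tau^2\psi\le\iint(4\tau-\Delta\tau)\psi\le4I_N.\tag{1.3}$$

Let $m_k=\max_{[k,k+1]}m$. Then $\sum_{k<N}m_k\le C_2(1+S_N)$, with $C_2\ge1$. Call $k<N$ *good* if $m_k\le2C_2e^{-2\rho_k}$. The other indices contribute at most $(1+S_N)/2$ to $S_N$, so
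$$\sum_{k\text{ good}}e^{-2\rho_k}\ge\tfrac12(S_N-1).\tag{1.4}$$
Fix $L$ with $e^{2L}=4C_2$, and let $k$ be good. At some height $y_k\in[k,k+1]$ the horizontal trajectory ends after length $\rho_k$, say on the side $x>0$.

If $\rho_k<L+1$, Lemma 1.2 gives
$$\int_k^{k+1}\tau(iy)\,dy\ge c\ge ce^{-2\rho_k}.$$
Otherwise consider the square $[\rho_k-L-1,\rho_k-L]\times[k,k+1]$. On it $\tau\ge c$ by Lemma 1.2, and
$$\psi\ge(e^{2L}-2C_2)e^{-2\rho_k}\ge e^{-2\rho_k}.$$
So the square contributes at least $ce^{-2\rho_k}$ to the left side of (1.3). Summing over the good $k$ and using (1.4) completes the proof. ∎

**Theorem 1.1.** *A holomorphic quadratic differential $\Phi\not\equiv0$ on $X$ is surjective if and only if it has no wide ray. More precisely, let $h$ be a complete harmonic embedding with Hopf differential $\Phi$. Then*
$$\gamma\mapsto\lim_{y\to\infty}h(\gamma(y))$$
*is a bijection from the set of wide rays, taken up to initial segments, onto the boundary of $h(X)$ in $\mathbb H^2$.*

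*Proof.* The first statement follows from the second. Indeed, a map onto $\mathbb H^2$ is complete, and a complete $h$ exists except when $\phi$ is constant on $\mathbb C$, in which case there are wide rays.

Let $\gamma$ be wide. By Proposition 1.1, $\tau$ is integrable along $\gamma$, and by Lemma 1.2 it tends to $0$. By (1.1) the speed of $h\circ\gamma$ is $2\sinh w=\tau/\sqrt{1-\tau}$. So $h\circ\gamma$ has finite length and converges in $\mathbb H^2$. The limit is not in $h(X)$, because $\tau$ is positive and continuous on $X$.

Conversely, let $q\in\mathbb H^2$ be a boundary point of the convex set $h(X)$. For $z\in X$, the geodesic segment $[h(z),q)$ lifts to a divergent path $\alpha$. This path has infinite $g$-length, while (0.1) gives
$$\int_\alpha\tau\,ds_g<\infty.\tag{1.5}$$
So $\inf_\alpha\tau=0$, and Lemma 1.1 yields
$$\tau(z)\le C_0\,d_{\mathbb H^2}(h(z),q).\tag{1.6}$$

Let $U=h^{-1}(B(q,\epsilon))$ with $\epsilon$ small. By convexity, $U$ is connected and simply connected. By (1.6) and Lemma 1.2, each $z\in U$ is the center of a flat disk of radius $2$ on which $\tau\le\min\{C\tau(z),\frac12\}$.

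Choose a branch $x+iy=\int\sqrt\Phi$ on $U$. By (1.1), $x\circ h^{-1}$ is $\frac12$-Lipschitz. We may therefore normalize $x$ so that $x(z)\to0$ as $h(z)\to q$, and then $|x|\le\epsilon/2$. Let $\pi(z)$ be the point obtained by moving $z$ horizontally by $-x(z)$. In each flat disk, $\pi(z)$ moves along a single vertical trajectory with arc length parameter $y(z)$. Hence $\pi(z)=\gamma(y(z))$ on all of $U$, for one parametrized vertical trajectory $\gamma$. Moreover
$$\tau(\pi(z))\le C\tau(z),\qquad d_{\mathbb H^2}\big(h(\pi(z)),h(z)\big)\le C|x(z)|.\tag{1.7}$$

As $h(z)\to q$ we have $\tau(\gamma(y(z)))\to0$, so $|y(z)|\to\infty$ by Lemma 1.2. The sets $h(X)\cap B(q,\epsilon')$ are connected, so after changing the branch we may assume that $y(z)\to+\infty$. Take a path $\alpha\subset U$ as above. Since $|dy|\le ds_g$, (1.5) and (1.7) give
$$\int^\infty\tau(\gamma(y))\,dy\le C\int_\alpha\tau\,ds_g<\infty .$$
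By Proposition 1.1, $\gamma$ is wide. By (1.7), the limit of $h\circ\gamma$ is $q$.

Finally, let $\gamma_1$ be any vertical ray with $h\circ\gamma_1\to q$. Its tail lies in $U$. There $x$ is constant on it, and hence zero. So the tail is fixed by $\pi$, and it is a tail of $\gamma$. ∎

**Corollary 1.1.** *If some vertical ray has $\rho(y)\ge(\frac12+\epsilon)\log y$ for some $\epsilon>0$ and all large $y$, then $\Phi$ is not surjective. This fails for $\epsilon=0$.*

*Proof.* Such a ray is wide. On the other hand, the domain $\{y>1,\ |x|<\frac12\log y\}$ is conformally a disk, and $d\zeta^2$ has no wide ray in it. ∎

A flat disk of radius $R$ about $\gamma(y)$ forces $\rho(y)\ge R$. So Corollary 1.1 replaces the constant $2\sqrt2$ in [A-T-W, Lemma 1.1] by the best possible one.

## §2 Surjective differentials on the plane

From now on $X=\mathbb C$. We first record two facts about flat charts.

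**Lemma 2.1.** *If $F$ is a flat chart on a domain star-shaped about $0$, then*
$$d_\Phi(F(\zeta),F(\zeta'))\ge|\zeta-\zeta'|.$$
*In particular, $F$ is univalent.*

*Proof.* If $\phi$ is a polynomial, then $(\mathbb C,d_\Phi)$ is complete, simply connected and flat with cone angles greater than $2\pi$. So it is a CAT(0) space. The images of $[0,\zeta]$ and $[0,\zeta']$ are geodesics, and the inequality is the law of cosines [B-H, Chapters II.1 and II.4].

In general, approximate $\phi$ by its Taylor polynomials. The corresponding charts converge to $F$ along the two segments, and the length of any fixed path converges. So the inequality passes to the limit. ∎

Let $S$ be the open 1-neighborhood of the half line $i[0,\infty)$. A *strip at $p$* is a flat chart $F:S\to\mathbb C$ with $F(0)=p$. Its image has infinite $\Phi$-area, and so is unbounded.

Let $\mathcal O_p$ be the set of entire $\phi$ such that $\phi(p)\ne0$ and $\phi\,dz^2$ has no strip at $p$. Let $\mathcal O_{p,j}$ be the set of $\phi$ such that $c\phi\in\mathcal O_p$ whenever $1/j\le|c|\le j$.

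**Lemma 2.2.** (i) *If $\phi\in\mathcal O_p$ for a dense set of points $p$, then $\phi\,dz^2$ is surjective.*

(ii) *Suppose that $\phi_k\to\phi$ locally uniformly, that $\phi(p)\neq0$, and that $F_k$ is a strip at $p$ for $\phi_k$. Then a subsequence of $F_k$ converges to a strip for $\phi$. Hence $\mathcal O_p$ and $\mathcal O_{p,j}$ are open.*

*Proof.* Along a wide ray $\rho\to\infty$, so there are strips at all points of some nonempty open set. Thus (i) follows from Theorem 1.1.

In (ii), the maps $F_k$ are univalent, $F_k(0)=p$, and $F_k'(0)^2\to1/\phi(p)$. So they form a normal family. Any limit satisfies $\phi(F)F'^2=1$. ∎

A *weight* is a positive continuous function $\omega$ on $[0,\infty)$ such that $r^{-N}\omega(r)\to\infty$ for every $N$.

**Theorem 2.1.** *Let $\phi_0\not\equiv0$ be entire and let $\omega$ be a weight. Then there is an entire function $P$ with $|P(z)|\le\omega(|z|)$ such that $P\phi_0\,dz^2$ is surjective. Moreover, $P$ can be chosen so that $e^{i\theta}P\phi_0\,dz^2$ is surjective for all $\theta$ in a dense $G_\delta$ set.*

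*Proof.* Let $\phi$ be entire with $\phi(p)\ne0$, and let $\kappa^2\phi(p)=1$. Put
$$\phi_\epsilon(z)=\big(1-\epsilon(z-p)\big)\phi(z).$$
We claim that for every $\delta>0$ there is a complex $\epsilon$ with $|\epsilon|<\delta$ such that $\phi_\epsilon$ has no strip at $p$ with $F'(0)=\kappa$.

Suppose instead that such a strip $F_\epsilon$ exists for all $|\epsilon|<\delta$. These maps form a normal family, and their Taylor coefficients at $0$ are holomorphic in $\epsilon$. So $F_\epsilon(\zeta)$ is holomorphic in $\epsilon$ for every $\zeta\in S$. Fix $\zeta\neq0$ and put
$$G(\epsilon)=\epsilon\,(F_\epsilon(\zeta)-p).$$
The function $G$ omits $1$, because a flat chart avoids the zeros. It vanishes only at $\epsilon=0$, because $F_\epsilon$ is univalent. Hence the branch of $\sqrt{1-G}$ that equals $1$ at $\epsilon=0$ omits $0$ and $-1$. Landau's theorem gives
$$|F_0(\zeta)-p|=|G'(0)|\le C/\delta$$
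with $C$ absolute. So $F_0$ is bounded, a contradiction. This proves the claim.

Now apply the claim to $\phi_\epsilon$ and $-\kappa$. By Lemma 2.2(ii), the first conclusion persists if the second perturbation is small. So there are polynomials $R$ of degree at most $2$, arbitrarily close to $1$, with $R\phi\in\mathcal O_p$.

Let $\mathcal B$ be the Banach space obtained by completing the polynomials in the norm $\sup|P(z)|/\omega(|z|)$. If $\phi_0(p)\ne0$, we have shown that
$$\{P\in\mathcal B: e^{i\theta}P\phi_0\in\mathcal O_p\}$$
is dense, and it is open by Lemma 2.2(ii). Let $p$ run through a countable dense set on which $\phi_0\ne0$, and let $\theta$ run through the rationals. By Baire's theorem, some $P$ of norm less than $1$ lies in all these sets.

For this $P$ and each of these $p$, the set of $\theta$ with $e^{i\theta}P\phi_0\in\mathcal O_p$ is open and contains the rationals. Lemma 2.2(i) finishes the proof. ∎

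Taking $\phi_0=1$, we see that polynomial growth is the only growth condition that excludes surjectivity. Taking $\phi_0=e^Q$ gives a surjective $Pe^Qdz^2$ with $P$ of order zero.

Zeros are not needed if we allow fast growth. In particular, [A-T-W, Theorem 1.2] on iterated exponentials does not extend to all zero-free differentials.

**Proposition 2.1.** *There is an entire function $f$ such that $ce^fdz^2$ is surjective for every $c\ne0$.*

*Proof.* By Baire's theorem it suffices to show that the open set $\{f:e^f\in\mathcal O_{p,j}\}$ is dense in the space of entire functions. Given $f$ and a large $R>|p|$, put $f_N=f+(z/R)^N$.

Suppose that $c_Ne^{f_N}$ has a strip $F_N$ at $p$ for infinitely many $N$, where $1/j\le|c_N|\le j$. Pass to a subsequence with $c_N\to c$ and $F_N\to F$, where $F$ is univalent. Then $c_Ne^{f_N}=((F_N^{-1})')^2$ is locally bounded on $F(S)$. But this sequence is unbounded on every open subset of $\{|z|>R\}$. So $F(S)\subset\{|z|<R\}$, and $F$ is a bounded strip for $ce^f$. This is impossible. ∎

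## §3 Non-surjectivity for almost all rotations

Let $\phi(0)\ne0$ and choose a flat chart with $F(0)=0$. Continue it as far as possible along each radius, and write
$$\gamma_\alpha(s)=F(se^{i\alpha}),\qquad 0\le s<\ell(\alpha)\le\infty.$$
The resulting domain of $F$ is called the *star* of $\phi$. If $\ell(\alpha)=\infty$, then $\gamma_\alpha$ is a vertical ray of $e^{i\theta}\Phi$ for $\theta=\pi-2\alpha$.

The next lemma is in the spirit of Gross's star theorem [N], but it also provides room around the rays.

**Lemma 3.1.** *Let $\phi$ have finite order and let $J$ be an open set of directions. Suppose that for every $N$ there is a constant $C_N$ such that*
$$|\gamma_\alpha(s)|^N\le C_N(1+s)\qquad(\alpha\in J,\ s<\ell(\alpha)).\tag{3.1}$$
*Then for all $\alpha\in J$ outside a set of Hausdorff dimension zero, $\gamma_\alpha$ is a wide ray of $e^{i(\pi-2\alpha)}\Phi$.*

*Proof.* Let $A_T=\{\alpha\in J:\ell(\alpha)\le T\}$. For $\alpha\in A_T$ the curve $\gamma_\alpha$ is bounded. So it ends at a zero of $\phi$, of modulus at most $(C_N(1+T))^{1/N}$. By Lemma 2.1, different directions end at different zeros. Since $\phi$ has finite order, $\#A_T=O(T^\epsilon)$ for every $\epsilon>0$.

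Let $E$ be the set of $\alpha$ that lie within $2^{-j/2}$ of $A_{2^{j+2}}$ for infinitely many $j$. The series $\sum_j\#A_{2^{j+2}}\,2^{-jt/2}$ converges for every $t>0$, so $E$ has dimension zero.

Let $\alpha\in J\setminus E$, let $j$ be large, and let $2^j\le s\le2^{j+1}$. The disk of radius $2^{j/2-1}$ about $se^{i\alpha}$ consists of points with modulus less than $2^{j+2}$ and argument in $J\setminus A_{2^{j+2}}$. So it lies in the star. Hence $\rho(s)\ge\sqrt s/4$ for large $s$. ∎

**Theorem 3.1.** *Let $\phi\not\equiv0$ be entire, and suppose that one of the following holds:*

(a) *$\phi=Pe^Q$, where $Q$ is a polynomial of degree $n\ge1$ and $P$ is entire of order less than $n$;*

(b) *$\phi$ has order less than $1/2$.*

*Then the set of $\theta$ for which $e^{i\theta}\phi\,dz^2$ is surjective has Hausdorff dimension zero.*

*Proof.* We may assume that $\phi(0)\ne0$.

*Case* (b). A polynomial differential is never surjective [HTTW], so let $\phi$ be transcendental. Let $m(r)$ and $M(r)$ be its minimum and maximum moduli. Choose $\beta<1/2$ greater than its order. By Barry's form of the $\cos\pi\rho$ theorem [Ba], the set of $r$ with
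$$\log m(r)>\cos(\pi\beta)\log M(r)$$
has positive lower logarithmic density. So for some $\delta>0$ and all large $r$, it meets $[r^\delta,r]$ in a set of measure at least $1$.

Every path from $0$ to $|z|=r$ then has $\Phi$-length at least $M(r^\delta)^{\cos(\pi\beta)/2}$. This grows faster than any power of $r$. Thus (3.1) holds in all directions, and Lemma 3.1 and Theorem 1.1 apply.

*Case* (a). Rescale $z$ and absorb the lower terms of $Q$ into $P$. Then $\phi=Pe^{z^n}$, where $P$ has order less than some $\beta<n$. We use three standard facts about $P$ in the disk $|z|\le r$, for large $r$ (see [Le, Chapter I]).

- $\log|P|\le r^\beta$, and $P$ has at most $r^\beta$ zeros.
- $\log|P|\ge-r^\beta$ outside a family of disks whose radii sum to at most $1$. This is Cartan's estimate.
- $\arg P$ changes by $O(r^\beta)$ along a zero-free radial segment or circular arc centered at $0$. This follows from $P'/P=\sum_{|a|\le2r}(z-a)^{-1}+O(r^{\beta-1})$, where $a$ runs through the zeros.

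Take a large $r_0$ with no zero on $|z|=r_0$. For $0\le j<n$ put
$$W_j=\Big\{|z|\ge r_0,\ \Big|\arg z-\frac{(2j+1)\pi}{n}\Big|\le\frac\pi{4n}\Big\}.$$
On $W_j$ we have $|\phi|^{1/2}\le e^{-|z|^n/3}$. So the $\Phi$-diameter of $W_j$ tends to $0$ as $r_0\to\infty$.

Let $B_j(r_0)$ be the closure of the set of $\alpha$ for which $\gamma_\alpha$ meets $W_j$. By Lemma 2.1, the diameter of $B_j(r_0)$ tends to $0$. These sets decrease with $r_0$, so their intersection has at most one point. It therefore suffices to prove (3.1), for each fixed large $r_0$, on the complement $J$ of $\bigcup_jB_j(r_0)$.

Let $\alpha\in J$, and suppose that $\gamma_\alpha$ first reaches a large zero-free circle $|z|=r$ at the point $z^*$. Let $\Gamma$ be the arc of $\gamma_\alpha$ from its last previous point on $|z|=r_0$ to $z^*$. This simple arc avoids all the $W_j$. After a rotation by an $n$-th root of unity, it lies in $|\arg z|<3\pi/(4n)$.

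Complete $\Gamma$ to a Jordan curve, using arcs of the two circles and a zero-free radial segment with argument in $(3\pi/(4n),\pi/n)$. By the argument principle, $\arg P$ changes by $O(r^\beta)$ along $\Gamma$. By the theorem of turning tangents, $\arg\gamma_\alpha'$ changes by $O(1)$ along $\Gamma$. But $\phi(\gamma_\alpha)\gamma_\alpha'^2$ is constant, and $\arg\phi=\operatorname{Im}z^n+\arg P$. Hence
$$|\operatorname{Im}(z^*)^n|\le Cr^\beta,$$
where $C$ does not depend on $\alpha$.

Since $|\arg(z^*)^n|<3\pi/4$, it follows that $\operatorname{Re}z^n\ge r^n/4$ on the disk $|z-z^*|\le3$, once $r$ is large. Inside this disk, the part of $\Gamma$ outside the exceptional disks has Euclidean length at least $1$. So the $\Phi$-length of $\Gamma$ is at least $\exp(r^n/8-r^\beta/2)$. This proves (3.1). ∎

**Remark 3.1.** By Theorem 2.1, the exceptional set can be residual in both cases.

## §4 Sharpness of the order 1/2

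For $\frac12<\lambda<1$ put $\|f\|_\lambda=\sup|f(z)|e^{-|z|^\lambda}$. We shall obstruct all the rays in an arc of directions by a perturbation that is small in this norm.

To *insert a half plane* along a straight ray from a point $v$ means to cut along the ray and glue the two halves of the boundary of a Euclidean half plane to the two banks. The quadratic differential extends over the half plane and acquires a simple zero at $v$.

**Lemma 4.1.** *For each $\lambda\in(\frac12,1)$ there is a $\delta>0$ with the following property. Let $\phi$ be a polynomial with $\phi(0)\ne0$, let $I$ be a closed arc of directions of length at most $\delta$ on which $\ell=\infty$, and let $\epsilon>0$. Then there are polynomials $\psi$ with $\psi(0)=\phi(0)$ and $\|\psi-\phi\|_\lambda$ arbitrarily small, such that:*

(i) *the star of $\psi$ is that of $\phi$ with finitely many radial half lines removed, all with directions in $I$;*

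(ii) *every ray from $0$ with direction in $I$ is at distance less than $\epsilon$ from the removed set.*

*Proof.* Define $\delta$ by $\pi+13\delta=2\pi\lambda$. Let $\Sigma$ be the flat sector swept out by the $\gamma_\alpha$ with $\alpha\in I$. Take $T$ large, and put
$$d_k=T\sqrt k,\qquad t_k=d_{k+1}-d_k.$$
Take $K$ so large that $\delta d_K/K<\epsilon$.

*The construction.* On each of the two sides of $\Sigma$, insert half planes $H_1,\dots,H_K$ in succession. Here $H_k$ is inserted along the part of that side beyond distance $d_k$, so that it lies between $H_{k-1}$ and $\Sigma$. Then choose $K$ equally spaced directions inside $I$, and insert a half plane along each, starting at distance $d_K$. We say that the zeros created at distance $d_k$ have *level* $k$. There are two zeros of each level $k<K$, and $K+2$ of level $K$.

The new surface is a complete flat plane with finitely many cone points. By Huber's theorem it is conformally $\mathbb C$. Its differential $\psi\,dz^2$ has finitely many zeros and a complete metric, so $\psi$ is a polynomial [O, Lemma 9.6]. Choose the new coordinate to agree with the old one to first order at $0$. Then $\psi(0)=\phi(0)$, and (i) and (ii) hold.

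The $\Phi$-ball of radius $T$ about $0$ is unchanged. So it embeds in the new plane by a univalent map $\iota$ with $\iota(0)=0$ and $\iota'(0)=1$. By Koebe's theorems, as $T\to\infty$ the map $\iota$ tends locally uniformly to the identity, and its image contains a disk $\{|z|\le R\}$ with $R\to\infty$. Hence
$$\psi=\tilde\phi\prod_a(1-z/a),\tag{4.1}$$
where $a$ runs through the new zeros, $\deg\tilde\phi=\deg\phi$, and $\tilde\phi\to\phi$. We must show that the new zeros are far out.

*A test function.* On the old surface let $d=d_\Phi(0,\cdot)$. On a half plane inserted at $v$, use polar coordinates $(t,\vartheta)$ about $v$ and put $d=d(v)+t$. On $H_k$, let $\vartheta=\pi$ be the edge that starts along $\Sigma$. Put $A=\log^+(d/T)$, and define $B$ as follows.

- On the old surface outside $\Sigma$, $B=\pi$.
- On $\Sigma$, $B$ is the piecewise linear function of $d$ with $B=\pi k$ at $d=d_k$ for $1\le k\le K$. It is constant for $d\le d_1$ and for $d\ge d_K$.
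- On $H_k$ with $k<K$, $B=\pi k+\vartheta\min(1,t/t_k)$.
- On the remaining half planes, $B=\pi K$.

These definitions agree along the seams, so $B$ is locally Lipschitz. Let
$$f=\log\big(|A+iB|/\pi\big).$$
Then $f=0$ on $\{|z|\le R\}$. Each zero of level $k$ is the endpoint of a ray going to infinity on which $f\ge\log k$.

We estimate the Dirichlet integral $E_k$ of $\min(f,\log k)$ for $2\le k\le K$. Only the region $B<\pi k$ contributes. Below, $C$ may depend on $\phi$ and $\lambda$, but not on $T$, $K$ or $k$.

On the old surface outside $\Sigma$ we have $|\nabla f|^2\le d^{-2}(A^2+\pi^2)^{-1}$. The area of $\{d\le s\}$ there is at most $Cs^2$ for $s\ge1$. Summing over the shells $e^jT\le d\le e^{j+1}T$ shows that this part contributes at most $C$.

On $\Sigma\cap\{d_j\le d\le d_{j+1}\}$ we have $jt_j\ge d/4$, so $|\nabla f|\le5/d$. Thus $\Sigma$ contributes at most $25\delta\log(d_k/T)\le13\delta\log k$.

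On $H_j$ with $j<k$, the half disk $t\le t_j$ has $|\nabla f|\le C/(jt_j)$ and contributes at most $C/j^2$. For $t\ge t_j$, the gradients of $A$ and $B$ are orthogonal and have length at most $1/t$. Also $A\ge\log^+(t/T)$ and $B\ge\pi j$. So this part contributes at most
$$\pi\int_{t_j}^\infty\frac{dt}{t\big((\log^+(t/T))^2+\pi^2j^2\big)}\le\frac{\pi}{2j}+\frac{C\log 2j}{j^2}.$$
Adding the two sides, we obtain
$$E_k\le(\pi+13\delta)\log k+C=2\pi\lambda\log k+C.$$

*The new zeros.* Let $a$ be a zero of level $k\ge2$, and consider the curves joining $\{|z|\le R\}$ to the ray from $a$. Their extremal length is at least $(\log k)^2/E_k$. By Grötzsch's theorem [Ah, Chapter 4], it is at most $\frac1{2\pi}\log(4|a|/R)$. Hence
$$|a|\ge C^{-1}Rk^{1/\lambda},$$
and this also holds for $k=1$.

So at most $C(r/R)^\lambda$ new zeros lie in $|z|\le r$. Since $\lambda<1$, it follows that
$$\Big|\prod_a(1-z/a)-1\Big|\le\exp\big(C(|z|/R)^\lambda\big)-1 .$$
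With (4.1), this gives $\|\psi-\phi\|_\lambda\to0$ as $T\to\infty$. ∎

**Theorem 4.1.** *There is an entire function $\phi$ of order $1/2$ such that $c\phi\,dz^2$ is surjective for every $c\ne0$.*

*Proof.* The entire functions of order at most $1/2$ form a Fréchet space $\mathcal E$ under the norms $\|\cdot\|_\lambda$. Polynomials are dense in $\mathcal E$, and translations are homeomorphisms. By Lemma 2.2 and Baire's theorem, it suffices to show that $\mathcal O_{0,j}\cap\mathcal E$ is dense in $\mathcal E$ for every $j$. The function so obtained has order exactly $1/2$, by Theorem 3.1.

Fix $\lambda$ and a polynomial $\phi$ with $\phi(0)\ne0$, and put $\epsilon=j^{-1/2}$. Call a direction *blocked* if the open $\epsilon$-neighborhood of the ray in that direction is not contained in the star. The blocked directions form an open set, which contains every $\alpha$ with $\ell(\alpha)<\infty$. If all directions are blocked, then $\phi\in\mathcal O_{0,j}$.

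By Lemma 2.1, $\ell$ is finite in only finitely many directions. So the unblocked directions are covered by finitely many closed arcs of length at most $\delta$, with disjoint interiors on which $\ell=\infty$.

If $\ell$ is finite at an endpoint of the first arc, shrink that arc slightly; this discards only blocked directions. Now apply Lemma 4.1 to it. All its directions become blocked, blocked directions stay blocked, and $\ell$ is unchanged in the interiors of the other arcs. After finitely many such steps we reach a polynomial in $\mathcal O_{0,j}$ that is as close to $\phi$ in $\|\cdot\|_\lambda$ as we wish. ∎

**Remark 4.1.** Writing this $\phi$ as $(\phi e^{-Q})e^Q$ shows that Theorem 3.1(a) also fails if $P$ is allowed to have order $n$.

## §5 Harmonic embeddings with prescribed image

We use the correspondence with surfaces in Minkowski space $\mathbb R^{2,1}$. Let $U:\mathbb R^2\to\mathbb R$ have a spacelike graph of constant mean curvature $1$, and put
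$$f_U(\xi)=\sup_x\big(x\cdot\xi-U(x)\big),\qquad\xi\in\mathbb S^1.$$
We need the following known results.

- The graph is complete and convex, so its principal curvatures lie in $[0,2]$ [C-Y, Tr].
- The map $U\mapsto f_U$ is a bijection onto the set of lower semicontinuous functions $\mathbb S^1\to(-\infty,\infty]$ that are finite at two or more points. If $f_U\ge f_{U'}$, then $U\le U'$ [B-S-S].
- Suppose that $L=\{f_U<\infty\}$ is a finite set with at least three points. Then the graph is conformally $\mathbb C$. Its Gauss map, which is $\nabla U$ in the Klein model, is a complete harmonic embedding onto the open ideal polygon with vertex set $L$. The Hopf differential is a polynomial of degree $\#L-2$ [C-T, HTTW].

In the last case, let $W_U:\mathbb R^2\to\mathbb C$ be the orientation preserving isothermal coordinate of the graph that fixes $0$ and $1$. Put $h_U=\nabla U\circ W_U^{-1}$.

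**Lemma 5.1.** *Let $U$ and $L$ be as in the last case, and let $a\in\mathbb S^1\setminus L$. Define $U_M$ by $f_{U_M}(a)=M$ and $f_{U_M}=f_U$ elsewhere. Then $h_{U_M}\to h_U$ smoothly on compact sets as $M\to\infty$.*

*Proof.* The functions $U_M$ decrease to a limit $U_\infty\ge U$. Fix $\eta$ in the interior of the convex hull of $L$. Then $U(x)-\eta\cdot x\to\infty$ as $|x|\to\infty$. So for $M\ge0$ the function $U_M(x)-\eta\cdot x$ attains its minimum in a fixed compact set, at a point where $\nabla U_M=\eta$.

The Gauss maps are 2-Lipschitz from the Euclidean plane to $\mathbb H^2$. Hence $|\nabla U_M|$ is locally uniformly bounded away from $1$. By elliptic regularity $U_M\to U_\infty$ smoothly on compact sets, and $U_\infty$ is spacelike with mean curvature $1$. We have $f_{U_M}\le f_{U_\infty}\le f_U$ for all $M$. So $f_{U_\infty}=f_U$, and therefore $U_\infty=U$.

The maps $W_{U_M}$ are locally uniformly quasiconformal, fix $0$ and $1$, and omit $\infty$. So they form a normal family. Any limit is a conformal embedding of the graph of $U$ into $\mathbb C$ that fixes $0$ and $1$. This graph is conformally $\mathbb C$, so the limit is $W_U$. The convergence is smooth by elliptic regularity, and the lemma follows. ∎

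**Theorem 5.1.** *Let $A\subset\partial\mathbb H^2$ be an infinite closed set and let $\omega$ be a weight. Then there is a complete harmonic embedding of $\mathbb C$ onto the interior of the convex hull of $A$ whose Hopf differential satisfies $|\phi(z)|\le\omega(|z|)$ for all large $|z|$.*

*Proof.* Let $a_1,a_2,\dots$ be distinct points that are dense in $A$, and let $\Pi_k$ be the open ideal polygon with vertices $a_1,\dots,a_k$. These polygons increase to the interior $\Omega$ of the convex hull of $A$. Choose compact sets $K_k\subset\Pi_k$ with $\bigcup_kK_k=\Omega$.

Starting at $k=3$, we use Lemma 5.1 to construct embeddings $h_k=h_{U_k}$ onto $\Pi_k$, with polynomial Hopf differentials $\phi_k\,dz^2$. Given $h_k$, choose $r_k\ge k$ so large that $h_k$ has the following properties on the disk $D_k=\{|z|\le r_k\}$:

- the Jacobian is positive;
- the image of the interior of $D_k$ contains $K_k$;
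- the $g$-distance from $0$ to $\partial D_k$ exceeds $k$.

These properties persist in a closed $C^1(D_k)$-ball about $h_k$ of some radius $\epsilon_k\in(0,1)$.

By Lemma 5.1 we may take $h_{k+1}$ within $2^{-k}\epsilon_j$ of $h_k$ in $C^1(D_j)$, for every $j\le k$. The polynomial $\phi_{k+1}$ has fixed degree, and it converges to $\phi_k$ as $M\to\infty$. So we may also require
$$|\phi_{k+1}(z)-\phi_k(z)|\le2^{-k}\omega(|z|)\qquad(z\in\mathbb C).$$

The limit $h=\lim h_k$ is harmonic and has the three properties on every $D_k$. So it is a local diffeomorphism, its metric $g$ is complete, and its image contains $\Omega$. It is injective, being a local diffeomorphism that is a locally uniform limit of injective maps. Its image is open and lies in the closure of the convex set $\Omega$, so it equals $\Omega$. Finally, $|\phi-\phi_3|\le\omega/4$, which gives the growth bound. ∎

Combining this with [HTTW] for finite sets, and with the convexity theorem recalled in the introduction, we obtain the full list of images.

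**Corollary 5.1.** *A subset of $\mathbb H^2$ is the image of a complete harmonic embedding of $\mathbb C$ if and only if it is the interior of the convex hull of a closed subset of $\partial\mathbb H^2$ with at least three points.*
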